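\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\LR}{\mathrm{LR}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\var}{var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\rf}{\par\noindent\hangindent2.3em\hangafter1 }
\begin{document}

\begin{center}\Large
LIKELIHOOD RATIO STATISTICS\\
FOR LARGE VECTOR AUTOREGRESSIONS\\
WITH UNRESTRICTED DYNAMICS AND LONG MEMORY
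\end{center}
\centerline{Claude. Autonomous unpublished manuscript}

\bigskip
\noindent We derive the asymptotic distributions of the likelihood ratio
statistics for lag order, Granger causality, block independence and
cointegration when the dimension of a vector autoregression is proportional to
the sample size. The coefficient matrices may have full rank and need not
commute, the innovations need only $4+\epsilon$ moments, and the data may have
long memory or unit roots. Null hypotheses and fixed alternatives are both
covered. The results follow from a joint central limit theorem for
log-determinants of sample covariance matrices of general linear processes,
proved by prewhitening in the frequency domain. The centering and the variance
are explicit in the solution of one fixed point equation for each determinant.

\section{Introduction}

Vector autoregressions (VARs) whose dimension $p$ is comparable to the sample
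size $n$ have attracted much attention; see Onatski and Wang (2018, 2019) and
Bykhovskaya and Gorin (2022a, 2022b). The standard Gaussian likelihood ratio
statistics for a VAR, including those of Geweke (1982) and the trace statistic
of Johansen (1991) for no cointegration, are signed sums of log-determinants of
sample covariance matrices. Each matrix belongs to a vector of current and
lagged observations. We therefore consider a $d$-dimensional process with
\begin{equation}\label{model}
(1-B)^qY_t=(1-B)^{q-\delta}\sum_{j=0}^\infty\Psi_jz_{t-j},\qquad t\in\Z .
\end{equation}
Here $B$ is the lag operator, the $\Psi_j$ are real $d\times m$ matrices,
$\delta\ge0$ is the memory parameter, and $q>\delta-1/2$ is a nonnegative
integer. Let $S$ be $n^{-1}$ times the matrix of sums of squares and products
of the residuals of $Y_1,\dots,Y_n$ from regression on polynomials in $t$ of
degree less than $q$. The problem is to find the joint limit law of several
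variables $\log\det S$ when $d$ grows like $n$.

For independent observations the central limit theorem (CLT) is due to Bai and
Silverstein (2004). There are versions for independent entries with a variance
profile [Hachem et al.\ (2008)] and for separable dependence [Li et al.\
(2019)], and Diaz et al.\ (2020) study the covariance of linear statistics of
block Gaussian matrices. For linear processes, Liu et al.\ (2015) and
Bhattacharjee and Bose (2016) obtained limiting spectral distributions. Loubaton
and Mestre (2020) studied lagged vectors of independent Gaussian series. These
results do not give the law of a VAR likelihood ratio.

The work closest to ours concerns cointegration. Onatski and Wang (2019) found
the first order limit of Johansen's statistic for a Gaussian random walk fitted
by a VAR(1). Bykhovskaya and Gorin (2022a) found the limit law of the largest
roots of a modified problem. They conjectured Gaussian fluctuations for the sum
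over all roots and left its variance open. For a Gaussian VAR($k$), Bykhovskaya
and Gorin (2022b, Theorem 3 and Corollary 4) obtained the limiting distribution
of the roots and a one-sided first order bound for the full statistic. They
assume that \emph{all coefficient matrices of the error correction form have
rank $o(p)$}. They expect their results to extend to non-Gaussian errors, and
the behavior to change when the rank condition fails. To our knowledge, even the
first order limit was not known for general coefficient matrices.

We obtain the limit law with no condition of rank, sparsity, separability or
simultaneous diagonalizability. The starting point is the frequency domain
prewhitening that Shao (2009) used to test the independence of two univariate
long memory series. After division by the transfer function, the error at the
$j$th Fourier frequency has mean square $O(1/j)$ [cf.\ Robinson (1995)], so the
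pole of the spectrum costs only $O(\log n)$ in total. We prove a version of this
bound for subspaces. It allows us to replace $S$, whose norm may diverge, by a
bounded matrix in which the pole has become a zero, and to compute traces by
integrating over frequencies. Two things change in high dimension. The
prewhitening error can no longer be discarded, and is kept in the centering. In
addition, least squares reweights the frequencies, by a function that has to be
found from a nonlinear equation.

The proof also uses known random matrix tools: the matrix Dyson equation
[Haagerup and Thorbj{\o}rnsen (2005)], interpolation along its characteristics
[cf.\ von Soosten and Warzel (2019)], a Fock space factorization in the spirit
of Lehner (1999), the spectral inclusion theorems of Bandeira et al.\ (2023) and
Brailovskaya and van Handel (2024), and the cumulant method of Lytova and Pastur
(2009).

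We write $\zeta=e^{\ii\lambda}$ and
$\int\phi=(2\pi)^{-1}\int_{-\pi}^{\pi}\phi(\lambda)\,d\lambda$. The determinant
of the $k\times k$ Toeplitz matrix with symbol $\phi$ is $D_k(\phi)$. The
operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and
$\|\cdot\|_1$. A prime denotes the transpose and a star the adjoint. For
deterministic $\mu_n$ and bounded $V_n$, a random vector $\xi_n$ is called
$AN(\mu_n,V_n)$ if $\E e^{\ii\theta'(\xi_n-\mu_n)}-e^{-\theta'V_n\theta/2}\to0$
for every $\theta$.

Section 2 states the general results, and Section 3 evaluates them in an
example. All proofs are in the Appendix.

\section{The Statistics and Their Asymptotic Distributions}

The dimensions and the matrices $\Psi_j$ depend on $n$. The numbers $\delta,q$,
the law of the innovations and the constants $\epsilon,C>0$ do not. Put
\[
\Psi(\lambda)=\sum_j\Psi_j\zeta^j,\qquad F=\Psi\Psi^*,\qquad
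\omega=|1-\zeta|^{2\delta}.
\]

\begin{assumption}\label{a1}
The coordinates $z_{ti}$ are iid with mean zero, variance one and
$\E|z_{ti}|^{4+\epsilon}<\infty$. Let $\kappa=\E z_{ti}^4-3$.
\end{assumption}

\begin{assumption}\label{a2}
$d\le(1-\epsilon)n$ and $m\le Cn$.
\end{assumption}

\begin{assumption}\label{a3}
(i) $\|\Psi_j\|\le b_j:=C(1+j)^{-1-\epsilon}$.
(ii) $\int\log(x'Fx)\ge-C$ for all unit vectors $x\in\R^d$.
(iii) If $\delta>0$, then $\tr F(0)\ge\epsilon n$.
\end{assumption}

Condition (ii) says that no linear combination is almost perfectly predictable
from its own past. It permits $F$ to be singular at every frequency, as happens
when $Y_t$ stacks several lags. Condition (iii) says that a positive fraction of
the directions have memory $\delta$. The others may have smaller memory,
negative values included, since factors $(1-\zeta)^\nu$ with
$\nu\in[\epsilon,C]$ are compatible with (i) and (ii).

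For real positive definite $d\times d$ matrices $g$, let
\[
\Phi(g)=\int\log\{\omega+n^{-1}\tr(Fg)\}-n^{-1}\log\det g .
\]
By Lemma \ref{fixed}, $\Phi$ has a unique minimizer, denoted from now on by $g$.
It is the unique positive definite solution of
\begin{equation}\label{fp}
g^{-1}=\int\rho F,\qquad \rho=1/w,\qquad w=\omega+n^{-1}\tr(Fg).
\end{equation}
Let $\psi_i$ be the $i$th column of $\Psi$ and $N_i=\int\rho\,\psi_i\psi_i^*$.

Now take a fixed finite family of processes (\ref{model}), indexed by $a$ or $b$
and driven by the same innovations. Each has its own $d,\delta,q$ and $\Psi$.
Let $F_{ab}=\Psi_a(\lambda)\Psi_b(\lambda)^*$, and let $\cT_{ab}$ be the
integral operator on $L^2(d\lambda/2\pi)$ with kernel
\[
\cT_{ab}(\lambda,\lambda')=\sqrt{(\rho_a\rho_b)(\lambda)\,(\rho_a\rho_b)(\lambda')}\;
\frac1n\tr\{F_{ab}(\lambda)^*g_aF_{ab}(\lambda')g_b\}.
\]
This is a Gram kernel, so $\cT_{ab}$ is nonnegative and of finite rank. With
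$(\cJ\phi)(\lambda)=\phi(-\lambda)$, define
\begin{align}
\mu_a={}&\log\frac{D_{n-q_a}(|1-\zeta|^{2(q_a-\delta_a)}w_a)}{D_{n-q_a}(|1-\zeta|^{2q_a})}
-\log\det g_a-d_a\nonumber\\
&+\frac12\tr\{\cJ\log(I-\cT_{aa})\}-\frac{\kappa}{2n}\sum_{i=1}^m\tr\{(g_aN_{ai})^2\},\label{mean}\\
V_{ab}={}&-2\log\det(I-\cT_{ab})+\frac\kappa n\sum_{i=1}^m\tr(g_aN_{ai})\tr(g_bN_{bi}).\label{var}
\end{align}

\begin{theorem}\label{main}
Let every member of the family satisfy Assumptions \ref{a1}--\ref{a3}. Then
$\limsup\|\cT_{ab}\|<1$, the matrix $V$ is bounded, and
\[
(\log\det S_a)_a\quad\text{is}\quad AN(\mu,V).
\]
Moreover, $\mu_a=n\Phi_a(g_a)-d_a+O(\log n)$ and $V_{aa}\ge(d_a/n)^2$.
\end{theorem}

The assertion includes that each $S_a$ is nonsingular with probability tending
to one, even for discrete innovations. Singular matrices may be assigned any
value of $\log\det$.

In the next two subsections the observed series $X_t$ has dimension $p$ and
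follows (\ref{model}) with coefficients $C_j$ in place of $\Psi_j$. Write
$f=(\sum C_j\zeta^j)(\sum C_j\zeta^j)^*$. The fitted order $k$ is fixed.

\begin{assumption}\label{a4}
$m\le Cn$, $\|C_j\|\le b_j$, and $f\ge\epsilon|1-\zeta|^{2\nu}I$ for a fixed
$\nu\ge0$.
\end{assumption}

For example, let $A(B)X_t=z_t$, where $A$ is a matrix polynomial of fixed degree
whose coefficients have bounded norms. The assumption holds with $\delta=0$ if
$A(x)^{-1}$ is uniformly bounded on $|x|\le1+\epsilon$. It holds with $\delta=1$
if $(1-x)A(x)^{-1}$ is. It also covers moving average and fractional models, for
which the fitted VAR is misspecified.

\subsection{Lag Order, Causality and Independence}

Let $U_0,U_1,U_2$ be disjoint sets of coordinates of $(X_t,\dots,X_{t-k})$.
Regress $U_0$ on $U_1$, $U_2$ and the polynomials of degree less than $q$. The
likelihood ratio statistic for excluding $U_1$ satisfies
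\[
\LR/n=\log\det S(U_0,U_2)+\log\det S(U_1,U_2)-\log\det S(U_0,U_1,U_2)-\log\det S(U_2).
\]
An empty set contributes zero. For a lag order test, $U_0=X_t$ and $U_1$ holds
the highest lags. For Granger causality, $U_0$ is one block of $X_t$ and $U_1$
holds the lags of another. Geweke's statistic for the independence of two blocks
is a sum of three such statistics. Let $\theta=(1,1,-1,-1)'$, and compute $\mu$
and $V$ for the four vectors displayed.

\begin{theorem}\label{lag}
Let Assumptions \ref{a1} and \ref{a4} hold, with
$|U_0|+|U_1|+|U_2|\le(1-\epsilon)n$. If $\delta>0$, assume also that
$f(0)\ge\epsilon I$ and that each nonempty $U_j$ has at least $\epsilon n$
elements. Then $\LR/n$ is $AN(\theta'\mu,\theta'V\theta)$. Any fixed number of
such statistics are jointly asymptotically normal, with covariances obtained
from (\ref{var}).
\end{theorem}

\subsection{Cointegration}

Let $\Delta X_t=\sum_jC_jz_{t-j}$, where $\Delta=1-B$. Fit a VAR($k$) to the
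levels with $q_1\ge1$ polynomial terms, and a VAR($k-1$) to the differences with
$q_0\ge0$ polynomial terms. Johansen's trace statistic for no cointegration
satisfies
\begin{align}
\LR_J/n={}&\log\det S(\Delta X_t,\dots,\Delta X_{t-k+1})+\log\det S(X_{t-1},\dots,X_{t-k})\nonumber\\
&-\log\det S(X_t,\dots,X_{t-k})-\log\det S(\Delta X_{t-1},\dots,\Delta X_{t-k+1}).\label{joh}
\end{align}
The choices $(q_0,q_1)=(0,1),(1,1),(1,2)$ give a restricted constant, an
unrestricted constant and a restricted trend. Compute $\mu$ and $V$ with
$(\delta,q)=(1,q_1)$ for levels and $(0,q_0)$ for differences.

\begin{theorem}\label{coint}
Let Assumptions \ref{a1} and \ref{a4} hold, with $(k+1)p\le(1-\epsilon)n$ and
$\tr f(0)\ge\epsilon n$. Then $\LR_J/n$ is $AN(\theta'\mu,\theta'V\theta)$.
\end{theorem}

The short run matrices may have full rank, and the true cointegration rank may
be zero or proportional to $p$.

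\begin{remark}
The limits depend on the dynamics, and Section 3 shows that this is unavoidable.
The theorems thus describe the size and power of the classical procedures. They
do not supply a feasible test for unknown dense dynamics. Division by
$(\theta'V\theta)^{1/2}$ gives a standard normal limit whenever this quantity
stays away from zero. We verify that for single determinants and for the example
below, but not for every contrast.
\end{remark}

\section{An Explicit Example}

Let $c=p/n$, $s_x=1-xc$ and $e_x=s_x\log s_x$.

\begin{theorem}\label{example}
Let $\Delta X_t=\gamma\Delta X_{t-1}+z_t$ be stationary, $|\gamma|<1$. Suppose
that Assumption \ref{a1} holds and $c\to c_*\in(0,1/(k+1))$.

(a) If $\gamma=0$, then $(\LR_J/n-\mu_J)/\sigma_J\to_DN(0,1)$, where
\begin{align*}
\mu_J&=n(e_{k+1}-e_k-e_{k-1}+e_{k-2})
+\Big(q_1+\frac12\Big)\log\frac{s_{k-2}}{s_{k+1}}
-\Big(q_0+\frac52\Big)\log\frac{s_{k-1}}{s_k},\\
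\sigma_J^2&=2\log\frac{s_k^3s_{k-1}^3}{s_{k+1}s_{k-2}s_{k-1/2}^4}.
\end{align*}

(b) In general $\LR_J/n^2\to_pL(\gamma)$, where, with $s_x$ evaluated at $c_*$,
\[
L'(0)=\frac{4c_*^3}{s_{k-1}s_{k-2}}>0 .
\]
\end{theorem}

The fourth cumulant cancels in (a). For small $c$, the formulas give $\LR_J$ a
center near $2p^2+(3q_1-q_0-1)p$ and a variance near $3p^2$. The leading terms
agree with the moments fitted numerically by Doornik (1998). We have not carried
out simulations of our own.

Part (b) confirms that the limit changes when the small rank condition fails.
For $k\ge2$ the model is correctly specified and has no cointegration. Even so,
for every sufficiently small $\gamma>0$, an upper tail test calibrated at
$\gamma=0$ rejects with probability tending to one.

\bigskip
\centerline{REFERENCES}
\bigskip

\rf Bai, Z. D. \& J. W. Silverstein (2004) CLT for linear spectral statistics of large-dimensional sample covariance matrices. {\it Annals of Probability} 32, 553-605.
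\rf Bandeira, A. S., M. T. Boedihardjo \& R. van Handel (2023) Matrix concentration inequalities and free probability. {\it Inventiones Mathematicae} 234, 419-487.
\rf Bhattacharjee, M. \& A. Bose (2016) Large sample behaviour of high dimensional autocovariance matrices. {\it Annals of Statistics} 44, 598-628.
\rf Brailovskaya, T. \& R. van Handel (2024) Universality and sharp matrix concentration inequalities. {\it Geometric and Functional Analysis} 34, 1734-1838.
\rf Bykhovskaya, A. \& V. Gorin (2022a) Cointegration in large VARs. {\it Annals of Statistics} 50, 1593-1617.
\rf Bykhovskaya, A. \& V. Gorin (2022b) Asymptotics of cointegration tests for high-dimensional VAR($k$). arXiv:2202.07150.
\rf Diaz, M., J. A. Mingo \& S. T. Belinschi (2020) On the global fluctuations of block Gaussian matrices. {\it Probability Theory and Related Fields} 176, 599-648.
\rf Doornik, J. A. (1998) Approximations to the asymptotic distributions of cointegration tests. {\it Journal of Economic Surveys} 12, 573-593.
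\rf Geweke, J. (1982) Measurement of linear dependence and feedback between multiple time series. {\it Journal of the American Statistical Association} 77, 304-313.
\rf Haagerup, U. \& S. Thorbj{\o}rnsen (2005) A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. {\it Annals of Mathematics} 162, 711-775.
\rf Hachem, W., P. Loubaton \& J. Najim (2008) A CLT for information-theoretic statistics of Gram random matrices with a given variance profile. {\it Annals of Applied Probability} 18, 2071-2130.
\rf Johansen, S. (1991) Estimation and hypothesis testing of cointegration vectors in Gaussian vector autoregressive models. {\it Econometrica} 59, 1551-1580.
\rf Lehner, F. (1999) Computing norms of free operators with matrix coefficients. {\it American Journal of Mathematics} 121, 453-486.
\rf Li, H., Y. Yin \& S. Zheng (2019) Central limit theorem for linear spectral statistics of general separable sample covariance matrices with applications. arXiv:1901.07746.
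\rf Liu, H., A. Aue \& D. Paul (2015) On the Mar\v{c}enko--Pastur law for linear time series. {\it Annals of Statistics} 43, 675-712.
\rf Loubaton, P. \& X. Mestre (2020) On the asymptotic behaviour of the eigenvalue distribution of block correlation matrices of high-dimensional time series. arXiv:2004.07226.
\rf Lytova, A. \& L. Pastur (2009) Central limit theorem for linear eigenvalue statistics of random matrices with independent entries. {\it Annals of Probability} 37, 1778-1840.
\rf Onatski, A. \& C. Wang (2018) Alternative asymptotics for cointegration tests in large VARs. {\it Econometrica} 86, 1465-1478.
\rf Onatski, A. \& C. Wang (2019) Extreme canonical correlations and high-dimensional cointegration analysis. {\it Journal of Econometrics} 212, 307-322.
\rf Robinson, P. M. (1995) Gaussian semiparametric estimation of long range dependence. {\it Annals of Statistics} 23, 1630-1661.
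\rf Shao, X. (2009) A generalized portmanteau test for independence between two stationary time series. {\it Econometric Theory} 25, 195-210.
\rf von Soosten, P. \& S. Warzel (2019) Random characteristics for Wigner matrices. {\it Electronic Communications in Probability} 24.
\rf Widom, H. (1973) Toeplitz determinants with singular generating functions. {\it American Journal of Mathematics} 95, 333-383.

\section{Appendix}

Positive constants $C,c_0$ may change between occurrences, and $n$ is large. We
drop the index $a$ when only one process is involved. When two are involved, a
tilde marks the second.

We begin with the prewhitened form of $S$. Identify $\ell^2(\Z)$ with
$L^2(d\lambda/2\pi)$ by sending the unit vector $\mathbf e_t$ to $\zeta^t$, and
let $[\phi]$ be multiplication by $\phi$. Let $\Theta$ map $x\in\ell^2(\Z)$ to
$((1-B)^{q-\delta}x_t)_{q<t\le n}$. Its rows are square summable because
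$q-\delta>-1/2$. Put
\[
P=(\Theta\Theta')^{-1/2}\Theta,\qquad \T(\phi)=P[\phi]P',\qquad
L_j=P[\zeta^j],\qquad \Omega=\T(\omega).
\]
Then $PP'=I$, and $\Theta[\phi]\Theta'$ is Toeplitz with symbol
$|1-\zeta|^{2(q-\delta)}\phi$. Let $\mathcal D$ be the $(n-q)\times n$ matrix of
$q$th differences. Detrending is the projection
$\mathcal D'(\mathcal D\mathcal D')^{-1}\mathcal D$, and
$\mathcal D\mathcal D'=\Theta[\omega]\Theta'$. With $Z=(z_{ti})$, model
(\ref{model}) therefore gives exactly
\begin{equation}\label{white}
S=H'\Omega^{-1}H,\quad H=\frac1{\sqrt n}\sum_jL_jZ\Psi_j',\quad
\left|\det\begin{pmatrix}\Omega&H\\H'&0\end{pmatrix}\right|=\det\Omega\det S .
\end{equation}

For $\alpha=(t,i)$ let $H_\alpha=n^{-1/2}\sum_jL_j\mathbf e_t(\Psi_j\mathbf e_i)'$, and set
\[
A_\alpha=\begin{pmatrix}0&H_\alpha\\H_\alpha'&0\end{pmatrix},\qquad
R=\T(w)^{-1},\qquad M=\begin{pmatrix}R&0\\0&-g\end{pmatrix}.
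\]
The symbols $A_\alpha$ and $M$ also denote the direct sums of these matrices over
the family. Define
\[
A(z)=\sum_\alpha z_\alpha A_\alpha,\qquad \cS[X]=\sum_\alpha A_\alpha XA_\alpha,\qquad
\cK[X]=M\cS[X]M .
\]
On the block belonging to a pair of processes, summing over $t$ and $i$ gives
\begin{equation}\label{blocks}
\begin{aligned}
\cS[X]_{11}&=\cS_1[X_{22}]:=n^{-1}\sum_{j,l}L_j\tilde L_l'\,\tr(\Psi_j'X_{22}\tilde\Psi_l),\\
\cS[X]_{22}&=\cS_2[X_{11}]:=n^{-1}\sum_{j,l}\Psi_j\tilde\Psi_l'\,\tr(L_j'X_{11}\tilde L_l),\\
\cS[X]_{12}&=n^{-1}\sum_{j,l}L_j\tilde L_l'X_{21}'\Psi_j\tilde\Psi_l' ,
\end{aligned}
\end{equation}
and similarly for $\cS[X]_{21}$. Thus $\|\cS[X]\|\le C\|X\|$, and the
off-diagonal corners have norm at most $C\|X\|/n$. Since $\|L_j\|=1$ and
$\|L_j\|_2^2\le n$, Minkowski's inequality gives
\begin{equation}\label{size}
\|A_\alpha\|_1\le\frac C{\sqrt n},\qquad \sum_\alpha\|A_\alpha\|_1^2\le Cn,\qquad
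\sum_\alpha|\tr(XA_\alpha)|^2\le\frac Cn\|X\|_2^2 .
\end{equation}
For the last bound, note that
$\sum_\alpha|\tr(XH_\alpha)|^2=n^{-1}\|\sum_j\Psi_j'XL_j\|_2^2$. Finally, for
$0\le s\le1$ put
\[
K(s,z)=M^{-1}+s\cS[M]+\sqrt s\,A(z).
\]
As $\cS_1[g]=\T(w-\omega)$, for each process
\begin{equation}\label{end}
K(1,z)=\begin{pmatrix}\Omega&H\\H'&E\end{pmatrix},\qquad E=\cS_2[R]-g^{-1}.
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
Fix $\eta>0$ with $\eta(4+\epsilon)<\epsilon/2$, discard the indices with
$A_\alpha=0$, and put $h_\alpha=n^{-\eta}/\|A_\alpha\|_1$. By (\ref{size}),
$\sum_\alpha h_\alpha^{-4-\epsilon}\to0$. Hence $|z_\alpha|\le h_\alpha$ for all
$\alpha$ with probability tending to one. Let $\hat z_\alpha$ be
$z_\alpha\mathbf 1(|z_\alpha|\le h_\alpha)$ after centering and standardizing.
The mean removed is $O(h_\alpha^{-3-\epsilon})$, which changes $A(z)$ in trace
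norm by $O(\sum h_\alpha^{-4-\epsilon})$. The scale factor is
$1+O(h_\alpha^{-2-\epsilon})$. Since $\|X\|_1^2\le Cn\|X\|_2^2$, the change due
to scaling has expected squared trace norm at most
$Cn\sum\|A_\alpha\|_1^2h_\alpha^{-4-2\epsilon}=o(1)$. Therefore
\begin{equation}\label{trunc}
\|A(z)-A(\hat z)\|_1=o_p(1),\qquad \|\hat z_\alpha A_\alpha\|_1\le Cn^{-\eta}.
\end{equation}
The fourth cumulants of the $\hat z_\alpha$ tend to $\kappa$ uniformly.

Let $K=K(1,\hat z)$. By Lemma \ref{gap}, $\|K^{-1}\|\le C$ with probability
tending to one. By Lemma \ref{stab}, $\|E\|_1\le C\log n$ and $\|E\|_2\to0$.
Expand the determinant in (\ref{white}) around (\ref{end}), and use
(\ref{trunc}) and then (\ref{iso}). For each process,
\begin{align*}
\log\det S+\log\det\Omega&=\log|\det K|-\tr\{(K^{-1})_{22}E\}+o_p(1)\\
&=\log|\det K|+\tr(gE)+o_p(1).
\end{align*}
Also $\frac12\tr(M\cS[M])=-\tr(g\cS_2[R])=-d-\tr(gE)$. With $\Lambda$ as in
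(\ref{Lambda}), we obtain
\[
\log\det S=\log\frac{\det\T(w)}{\det\T(\omega)}-\log\det g-d+\Lambda+o_p(1).
\]
The ratio here is the one in (\ref{mean}). Lemmas \ref{gauss} and \ref{compare}
now give the CLT and the bounds on $\cT_{ab}$ and $V$.

Differentiate $\log\det\T(1+s(w-1))$ in $s$ and apply Lemma \ref{remainder}. This
gives $\log\det\T(w)=n\int\log w+O(\log n)$. By (\ref{widom}),
$\log\det\T(\omega)=O(\log n)$. The second line of (\ref{mean}) is bounded, so
the expansion of $\mu_a$ follows. Lastly,
\[
\tr\cT_{aa}=n^{-1}\int\|\rho\Psi^*g\Psi\|_2^2\ge n^{-1}\sum_i\{\tr(gN_i)\}^2,
\qquad \langle1,\cT_{aa}1\rangle=d/n .
\]
As $\kappa\ge-2$ and $-2\log(1-x)\ge2x+x^2$, we get
$V_{aa}\ge\tr\cT_{aa}^2\ge(d/n)^2$. \qed

\begin{lemma}\label{fixed}
The function $\Phi$ has a unique minimizer, which is the unique positive definite
solution of (\ref{fp}). It satisfies $c_0\le w\le C$ and $c_0I\le g\le CI$.
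\end{lemma}

\noindent{\bf Proof.}
For any positive definite $g$, the function $h=\tr(Fg)/\tr g$ is a convex
combination of functions $x'Fx$ with $|x|=1$. So $h\le C$ and $\int\log h\ge-C$.
Since $\int\log\omega=0$,
\[
\Phi(g)\ge\max\{0,\log(n^{-1}\tr g)-C\}-n^{-1}\log\det g .
\]
Because $d<n$, this tends to infinity as $g$ leaves the compact subsets of the
positive definite cone. A minimizer therefore exists, and (\ref{fp}) is the
condition for a critical point. Along $g^{1/2}e^{sX}g^{1/2}$, with $X\ne0$
symmetric, the log-determinant is linear in $s$. The integrand has the form
$\log(\omega+\sum_ic_ie^{sx_i})$ with $\omega$ and all $c_i$ positive almost
everywhere, so it is strictly convex. Any two points lie on such a curve, which
proves uniqueness.

Let $y=n^{-1}\tr g$ at the minimizer. By (\ref{fp}),
$\int\omega/w=1-d/n\ge\epsilon$. For large $y$, the set $\{h\le y^{-1/2}\}$ has
measure at most $C/\log y$. As $w=\omega+yh$, we find
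$\epsilon\le C/\log y+Cy^{-1/2}$. Hence $y\le C$ and $w\le C$. Jensen's
inequality gives $\int F\ge c_0I$, and then (\ref{fp}) gives $g\le CI$.

If $\delta=0$, then $w\ge1$. If $\delta>0$, let $w_0=\min w>0$. By Assumption
\ref{a3}(i),(iii), $\tr F\ge\epsilon n/2$ on a fixed neighborhood of zero. Outside
it, $w\ge\omega\ge c_0$. Inside it, the bound
$\|g^{-1}\|\le C\int1/\max(\omega,w_0)$ gives $w\ge c_0/\int\{1/\max(\omega,w_0)\}$.
Thus either $w_0\ge c_0$ or $\int w_0/\max(\omega,w_0)\ge c_0$. The last integral
tends to zero with $w_0$, so $w_0$ is bounded below in both cases. Then
$g\ge c_0I$ by (\ref{fp}). \qed

\begin{lemma}\label{stab}
We have $\|E\|\le Cn^{-1}\log n$. There is a constant $\varrho<1$ such that
$\|\cK^k[X]\|\le C\varrho^k\|X\|$ for all $k$ and $X$.
\end{lemma}

\noindent{\bf Proof.}
By Lemma \ref{remainder}, the functions $\omega,w,\rho$ and $x'Fx$, for $|x|=1$,
are regular. Since $R-\T(\rho)=R\{I-\T(w)\T(\rho)\}$, that lemma gives
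\begin{equation}\label{R}
\|R-\T(\rho)\|_1\le C\log n,\qquad \|P'RP-\Pi_0[\rho]\|_2\le C\log n ,
\end{equation}
where $\Pi_0$ projects on the coordinates $1,\dots,n$. By (\ref{blocks}),
$x'\cS_2[X]x=n^{-1}\tr\{X\T(x'Fx)\}$. Taking $X=R$ proves the bound on $E$.

On block diagonal matrices, $\cK$ exchanges the two corners through the positive
maps $\cK_1[X]=R\cS_1[X]R$ and $\cK_2[X]=g\cS_2[X]g$. We have
$\cK_1[g]=R-R\Omega R$, and
\[
x'\cS_2[R-R\Omega R]x=x'g^{-1}x-\int\rho^2\omega\,x'Fx+O(n^{-1}\log n).
\]
By Jensen's inequality and Assumption \ref{a3}(ii), the integral is at least
$c_0$. Hence $\cK_2\cK_1[g]\le(1-c_0)g$. Since $g$ is comparable to $I$ and both
maps are bounded, $\|\cK^k[I]\|\le C\varrho^k$. This also holds for the direct
sum. Finally, $\cK^k$ has the form $X\mapsto\sum_\iota W_\iota XW_\iota'$, so
$\|\cK^k[X]\|\le\|\cK^k[I]\|\,\|X\|$. \qed

\medskip
Let $\xi_\alpha$ be iid $N(0,1)$ and independent of $z$, and put
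$z^\tau=\sqrt\tau\hat z+\sqrt{1-\tau}\,\xi$.

\begin{lemma}\label{gap}
There is a fixed set $\mathcal I=\{c_0\le|x|\le C\}$ with the following property.
For every $D>0$, uniformly in $s,\tau\in[0,1]$, each of $K(s,\xi)$ and
$K(1,z^\tau)$ has spectrum in $\mathcal I$ with probability $1-O(n^{-D})$.
\end{lemma}

\noindent{\bf Proof.}
We use two published results. Let $A_0,A_\alpha$ be symmetric $N\times N$
matrices, $\sigma^2=\|\sum A_\alpha^2\|$ and
$v^2=\sup_{\|X\|_2\le1}\sum|\tr(XA_\alpha)|^2$. Let $l_\alpha$ be the creation
operators on the full Fock space, so that
$l_\alpha^*l_\beta=\mathbf 1(\alpha=\beta)$.
\begin{enumerate}
\item[(A)] [Bandeira et al.\ (2023)] With probability at least $1-e^{-x^2}$, the
spectrum of $A_0+A(\xi)$ lies within $C\{(v\sigma)^{1/2}(\log N)^{3/4}+vx\}$ of
the spectrum of $A_0\otimes1+\sum A_\alpha\otimes(l_\alpha+l_\alpha^*)$.
\item[(B)] [Brailovskaya and van Handel (2024)] Let the $y_\alpha$ be independent
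with mean zero, variance one and $\|y_\alpha A_\alpha\|\le r$. With probability
at least $1-Ne^{-x}$, the Hausdorff distance between the spectra of $A_0+A(y)$
and $A_0+A(\xi)$ is at most $C(vx^{1/2}+r^{1/3}\sigma^{2/3}x^{2/3}+rx)$.
\end{enumerate}
The constants are universal, so both statements pass to our convergent countable
sums. Here $N\le Cn$, $\sigma\le C$ and $v\le Cn^{-1/2}$.

Let $\cL=\sqrt s\sum A_\alpha\otimes l_\alpha$. Then $\cL^*X\cL=s\cS[X]$ for every
matrix $X$. The operator that (A) associates with $K(s,\xi)$ is
\[
M^{-1}+s\cS[M]+\cL+\cL^*=(I+M\cL)^*M^{-1}(I+M\cL).
\]
Moreover, $\|(\cL M)^k\|^2=s^k\|\cK^k[I]\|\le C\varrho^k$. As $M$ and $M^{-1}$
are bounded, the Neumann series shows that this operator and its inverse are
uniformly bounded. Statement (A) with $x=n^{1/4}$ proves the claim for
$K(s,\xi)$.

For $K(1,z^\tau)$, condition on $\xi$ and apply (B) with $r=Cn^{-\eta}$ and
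$x=n^{\eta/4}$. This replaces $\hat z$ by an independent Gaussian array and moves
the spectrum by $o(1)$. The resulting matrix has the law of $K(1,\xi)$. \qed

\medskip
Choose $\ell\in C_c^\infty(\R)$ equal to $\log|x|$ near $\mathcal I$. For
$K=K(s,\cdot)$ put $G=\ell'(K)$, with $\ell'$ the derivative, and
\begin{equation}\label{Lambda}
\Lambda_a=\tr\ell(K_a)+\log|\det M_a|-\frac s2\tr(M_a\cS[M_a]).
\end{equation}
By Fourier inversion and Duhamel's formula, the $k$th derivatives of $\ell(K)$
and $G$ in a direction $A$ have trace norm at most $C_k\|A\|_1^k$. Also, $G$ is
bounded and is Lipschitz in $K$ for $\|\cdot\|_2$. On the event of Lemma
\ref{gap}, $G$ and $\tr\ell(K)$ agree with $K^{-1}$ and $\log|\det K|$, together
with their derivatives. By (\ref{size}), the complementary event contributes
$O(n^{-D})$, for every $D$, to each expectation below. We omit these terms.

\begin{lemma}\label{gauss}
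We have $\limsup\|\cT_{ab}\|<1$ and $\tr\cT_{ab}\le C$. For $K=K(1,\xi)$, the
vector $(\Lambda_a)$ is asymptotically normal with means
$\frac12\tr\{\cJ\log(I-\cT_{aa})\}$ and covariances $-2\log\det(I-\cT_{ab})$.
Also, $\E\{x'(G-M)y\}^2\le C/n$ for all unit vectors $x,y$.
\end{lemma}

\noindent{\bf Proof.}
Let $K=K(s,\xi)$. All estimates are uniform in $s$. For deterministic $X,W$ with
$\|W\|\le1$, the Gaussian Poincar\'e inequality and (\ref{size}) give
\begin{equation}\label{poinc}
\var\tr(XG)+\var\tr(XGWG)\le C\|X\|_2^2/n .
\end{equation}
By (\ref{blocks}), both $\|\cS[G-\E G]\|$ and $\|\cS[GWG-\E GWG]\|$ are then
$O(1/n)$ in $L^2$.

The identity $KG=I$ reads $G=M-sM\cS[M]G-\sqrt sMA(\xi)G$. Gaussian integration
by parts yields $\E G=M+sM\E(\cS[G-M]G)$. So $U=\E G-M$ satisfies
\[
\|U-s\cK[U]\|\le C(\|U\|^2+n^{-1}).
\]
By Lemma \ref{stab}, $\|U\|\le C(\|U\|^2+n^{-1})$. Since $U$ is continuous in $s$
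and vanishes at $s=0$,
\begin{equation}\label{one}
\|\E G-M\|\le C/n .
\end{equation}
With (\ref{poinc}), this proves the last assertion. Multiplying the same identity
by $WG$ and integrating by parts gives
\[
\E GWG=MW\E G+sM\E(\cS[G-M]GWG)+sM\E(\cS[GWG]G).
\]
Consequently, in operator norm,
\begin{equation}\label{two}
\E GWG=\sum_{k\ge0}s^k\cK^k[MWM]+O(1/n).
\end{equation}

Let $\chi(s)=\E e^{\ii\theta'\Lambda}$, so that $\chi(0)=1$. Differentiate,
integrate by parts and use $\tr(X\cS[W])=\tr(W\cS[X])$. The result is
\begin{equation}\label{ode}
\frac{d\chi}{ds}=-\frac12\E\Big[\Big\{\ii\sum_a\theta_a\tr\big((G_a-M_a)\cS[G_a-M_a]\big)
+\sum_{a,b}\theta_a\theta_bQ_{ab}\Big\}e^{\ii\theta'\Lambda}\Big],
\end{equation}
where
\[
Q_{ab}=\sum_\alpha\tr(GA_\alpha)\tr(\tilde G\tilde A_\alpha)
=\frac4n\sum_{j,l}\tr(\Psi_j'G_{21}L_j\tilde L_l'\tilde G_{12}\tilde\Psi_l).
\]
In the first trace of (\ref{ode}), the diagonal corners contribute $n^{-1}$ times
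a summable series of products of two traces of $G-M$. By (\ref{poinc}) and
(\ref{one}), this is $O(1/n)$ in $L^1$. The off-diagonal corners contribute
\[
Q_a^\circ=\frac2n\sum_{j,l}\tr(\Psi_j'G_{21}L_lL_j'G_{12}\Psi_l).
\]

Apply (\ref{poinc}) and (\ref{two}), with $L_j\tilde L_l'$ or $L_lL_j'$ placed in
the upper left corner of the relevant block of $W$. Only odd powers of $\cK$
reach the lower right corner. Hence, in $L^1$,
\[
Q_{ab}=4\sum_{k\ge1}s^{2k-1}t_k+o(1),\qquad
Q_a^\circ=2\sum_{k\ge1}s^{2k-1}t_k^\circ+o(1),
\]
where $|t_k|+|t_k^\circ|\le C\varrho^{2k}$. For pairs $\pi=(j,l)$ and
$\pi'=(j',l')$ put
\[
u(\pi,\pi')=\tfrac1n\tr(L_{j'}'RL_j\tilde L_l'\tilde R\tilde L_{l'}),\qquad
v(\pi',\pi)=\tfrac1n\tr(\Psi_j'g\Psi_{j'}\tilde\Psi_{l'}'\tilde g\tilde\Psi_l).
\]
By (\ref{blocks}),
\[
t_k=\sum\prod_{h=1}^ku(\pi_h,\pi_h')\,v(\pi_h',\pi_{h+1}),\qquad \pi_{k+1}=\pi_1,
\]
with the sum over all $2k$ pairs. The expression for $t_k^\circ$ has $a=b$ and the
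two entries of $\pi_1$ exchanged in the first factor $u$.

The factors $u$ are bounded and $|v|\le Cb_jb_lb_{j'}b_{l'}$, so these series
converge uniformly in $n$. For fixed indices, (\ref{R}) gives
$u(\pi,\pi')=\int\rho\tilde\rho\,\zeta^{j-l-j'+l'}+o(1)$. Summing the Fourier
series $F_{ab}=\sum\zeta^{j-l}\Psi_j\tilde\Psi_l'$, we obtain for each fixed $k$
\[
t_k=\tr\cT_{ab}^k+o(1),\qquad t_k^\circ=\tr(\cJ\cT_{aa}^k)+o(1).
\]
The kernel of $\cT_{ab}$ is bounded, so $\tr\cT_{ab}\le C$. For one large fixed
$k$ we get $\|\cT_{ab}\|^k\le\tr\cT_{ab}^k\le1/2$. This proves the first
assertion and permits summation over $k$.

Equation (\ref{ode}) is now a linear differential equation with a bounded
deterministic coefficient and a uniform $o(1)$ error. Solve it, using
$\int_0^1s^{2k-1}ds=1/(2k)$. The means are $-\sum_k\tr(\cJ\cT_{aa}^k)/(2k)$ and
the covariances are $2\sum_k\tr(\cT_{ab}^k)/k$, as claimed. \qed

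\begin{lemma}\label{compare}
For $K=K(1,z^\tau)$ and deterministic $X$, uniformly in $\tau$,
\begin{equation}\label{iso}
\big(\E|\tr\{X(G-M)\}|^2\big)^{1/2}\le Cn^{-\eta/2}\|X\|_1 .
\end{equation}
At $\tau=1$ the CLT of Lemma \ref{gauss} holds once the terms containing $\kappa$
in (\ref{mean}) and (\ref{var}) are added to the means and covariances.
\end{lemma}

\noindent{\bf Proof.}
If $y$ has mean zero, variance one and cumulants $\kappa_3,\kappa_4$, Taylor's
formula gives
\[
\E y\phi(y)=\E\phi^{(1)}(y)+\frac{\kappa_3}2\E\phi^{(2)}(y)+\frac{\kappa_4}6\E\phi^{(3)}(y)
+O(\E|y|^5\|\phi^{(4)}\|_\infty).
\]
Write $\partial_\alpha$ for differentiation in the direction $A_\alpha$. We shall
use two functions $h$ of $K$, both with $|\partial_\alpha^kh|\le C\|A_\alpha\|_1^k$
for $k\le5$. For these,
\begin{equation}\label{cum}
\frac d{d\tau}\E h=\sum_\alpha\Big(\frac{\sqrt\tau\kappa_{3\alpha}}4\E\partial_\alpha^3h
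+\frac{\tau\kappa_{4\alpha}}{12}\E\partial_\alpha^4h\Big)+O(n^{-\eta}),
\end{equation}
since $\sum\|A_\alpha\|_1^5\E|\hat z_\alpha|^5\le Cn^{-\eta}\sum\|A_\alpha\|_1^4\le Cn^{-\eta}$.

First take $h=\{x'(G-M)y\}^2$ with $|x|=|y|=1$. For $2\le k\le4$,
\[
|\partial_\alpha^k(x'Gy)|\le Cn^{-(k-2)/2}|A_\alpha Gx|\,|A_\alpha Gy|,\qquad
\sum_\alpha|A_\alpha Gx|^2=x'G\cS[I]Gx\le C .
\]
Together with $|\partial_\alpha^k(x'Gy)|\le Cn^{-k/2}$, this shows that the sum in
(\ref{cum}) is $O(n^{-1/2})$. Lemma \ref{gauss} then gives $\E h\le Cn^{-\eta}$.
The singular value decomposition of $X$ yields (\ref{iso}).

Next take $h=e^{\ii\theta'\Lambda}$. For each process write
\[
A_\alpha=n^{-1/2}\sum_jb_j(\mathbf u_j\mathbf v_j'+\mathbf v_j\mathbf u_j'),\quad
\mathbf u_j=\binom{L_j\mathbf e_t}0,\quad \mathbf v_j=\binom0{\Psi_j\mathbf e_i/b_j}.
\]
These vectors have length at most one, and
\begin{equation}\label{ward}
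\sum_\alpha|\mathbf u_j|^2\le Cn^2,\qquad \sum_\alpha(\mathbf u_j'G\mathbf v_l)^2\le Cn .
\end{equation}
The ratio $\partial_\alpha^kh/h$ is a combination of monomials, with absolutely
summable weights that do not depend on $\alpha$. Each monomial is $n^{-k/2}$
times a product of $k$ bilinear forms in $G$. Among their $2k$ arguments, $k$ are
of type $\mathbf u$ and $k$ of type $\mathbf v$.

For $k=3$, at least one factor has the form $\mathbf u_j'G\mathbf v_l$. Replace
$G$ by $M$ in the other two. By (\ref{iso}), (\ref{ward}) and the Cauchy--Schwarz
inequality, the expected error summed over $\alpha$ is at most
$Cn^{-3/2}n^{1/2}n^{1-\eta/2}=o(1)$. What remains is
$n^{-3/2}\sum_\alpha y_\alpha\mathbf u_j'G\mathbf v_l$, where the $y_\alpha$ are
deterministic, include $\kappa_{3\alpha}$, and satisfy $\sum y_\alpha^2\le Cn^2$.
This equals $\tr(XG)$ for a matrix $X$ supported on an off-diagonal corner, with
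$\|X\|_2\le Cn^{-1/2}$. Thus $\|X\|_1\le C$ and $\tr(XM)=0$. By (\ref{iso}), the
third order terms in (\ref{cum}) are $o(1)$.

For $k=4$, replace $G$ by $M$ in all four factors. By (\ref{iso}) and
(\ref{ward}), the total error is $O(n^{-\eta/2})$. After this replacement the odd
derivatives of $\Lambda$ vanish. The second and fourth become $2\tr(gN_\alpha)$
and $-12\tr\{(gN_\alpha)^2\}$, where $N_\alpha=H_\alpha'RH_\alpha$. Solving
(\ref{cum}) shows that, up to $o(1)$, the characteristic function at $\tau=1$ is
the one at $\tau=0$ multiplied by
\[
\exp\Big[-\frac{\ii\kappa}2\sum_{\alpha,a}\theta_a\tr\{(g_aN_{a\alpha})^2\}
-\frac\kappa2\sum_\alpha\Big\{\sum_a\theta_a\tr(g_aN_{a\alpha})\Big\}^2\Big].
\]
Finally,
$nN_\alpha=\sum_{j,l}(P'RP)_{t+j,t+l}\Psi_j\mathbf e_i\mathbf e_i'\Psi_l'$, and
(\ref{R}) implies
\[
\sum_t\Big|(P'RP)_{t+j,t+l}-\mathbf 1(1\le t\le n)\int\rho\zeta^{j-l}\Big|^2
\le C\min(n,\,j+\log^2n).
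\]
By Minkowski's inequality and dominated convergence,
$\sum_\alpha\|N_\alpha-n^{-1}\mathbf 1(1\le t\le n)N_i\|_1^2\to0$. Since
$\sum_\alpha\|N_\alpha\|_1^2\le C$, we may make this substitution in the exponent.
The stated terms result. \qed

\medskip\noindent{\bf Proof of Theorems \ref{lag} and \ref{coint}.}
We check Assumptions \ref{a2} and \ref{a3} for each stacked vector. Only
Assumption \ref{a3}(ii) is not immediate. For a unit vector $x$, Assumption
\ref{a4} gives $x'Fx\ge\epsilon|1-\zeta|^{2\nu}h$, where $h$ is a nonnegative
trigonometric polynomial of degree at most $k$ with $\int h=1$. By the
Fej\'er--Riesz theorem, $h=h_0\prod_{j\le k}|1-x_j\zeta|^2$ with $|x_j|\le1$. Then
$h_0\ge4^{-k}$, so $\int\log h=\log h_0\ge-k\log4$. Theorem \ref{main} applies.
\qed

\medskip\noindent{\bf Proof of Theorem \ref{example}.}
Let $\gamma=0$. A stack of $r$ consecutive lags has
$\Psi=\mathbf z\otimes I_p$, where $\mathbf z=(1,\zeta,\dots,\zeta^{r-1})'$, up to
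a factor $\zeta$ that affects neither $\mu$ nor $V$. We solve (\ref{fp}) with
$g=g_0\otimes I_p$ and $w=w_r|1-\beta_r\zeta|^2$. Then $g_0$ is the inverse
covariance matrix of an AR(1) process, so
\[
\mathbf z^*g_0\mathbf z=w_r(1-\beta_r^2)+(r-1)w,\qquad \det g_0=w_r^r(1-\beta_r^2).
\]
Equation (\ref{fp}) becomes $s_{r-1}w=\omega+cw_r(1-\beta_r^2)$. For differences
the solution is $\beta_r=0$, $w_r=1/s_r$. For levels it is
\[
\beta_r=\frac{s_r}{s_{r-2}},\quad w_r=\frac{s_{r-2}}{s_rs_{r-1}},\quad\text{so that}\quad
1-\beta_r=\frac{2c}{s_{r-2}},\quad 1+\beta_r=\frac{2s_{r-1}}{s_{r-2}} .
\]
In both cases $\tr(gN_i)=\tr\{(gN_i)^2\}=r$. The signed sum of the four values of
$r$ in (\ref{joh}) is zero, so all terms in $\kappa$ cancel.

We next compute $\det(I-\cT_{ab})$ for stacks of lengths $r\ge r'\ge1$ with
parameters $\beta,\tilde\beta$. Let $\phi=\sqrt{1-\beta^2}/(1-\beta\zeta)$. Up to
a common unimodular factor, the span of the entries of $\sqrt\rho\,\mathbf z$ has
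the orthonormal basis $\phi,\zeta^{-1},\dots,\zeta^{-(r-1)}$. Hence $\cT_{ab}$ has
the same nonzero eigenvalues as $c\sum hh^*$, where $h$ runs through
\[
\zeta^{y-x},\qquad \zeta^y\phi,\qquad \zeta^{-x}\bar{\tilde\phi},\qquad \phi\bar{\tilde\phi}
\qquad(1\le x<r,\ 1\le y<r').
\]
Without the last function, $I-c\sum hh^*$ is block diagonal with respect to the
positive, zero and negative powers of $\zeta$. The middle block is $s_{r'-1}$. The
positive block is $\cE_{r'-1}$, where
\[
\cE_N=\diag(s_{(N-j)_+})_{j\ge1}-c\sum_{y=1}^N(\zeta^y\phi)(\zeta^y\phi)^* .
\]
With $\pi_N=s_1\cdots s_N$, we claim that $\det\cE_N=\pi_N$ and
$\langle\zeta\phi,\cE_N^{-1}\zeta\phi\rangle=1/s_N$. Both hold for $N=0$. Now
$\cE_{N+1}=(s_N\oplus\cE_N)-c(\zeta\phi)(\zeta\phi)^*$, with $\cE_N$ shifted by
one place, and $\zeta\phi=\sqrt{1-\beta^2}\,\zeta+\beta\zeta^2\phi$. The quadratic
form of $(s_N\oplus\cE_N)^{-1}$ at $\zeta\phi$ is therefore $1/s_N$. The rank one
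update formulas complete the induction.

If $r\le r'+1$, the negative block is a copy of $\cE_{r-1}$ with parameter
$\tilde\beta$. Also,
\[
(1-\beta\tilde\beta)\phi\bar{\tilde\phi}=\sqrt{(1-\beta^2)(1-\tilde\beta^2)}
+\beta\sqrt{1-\tilde\beta^2}\,\zeta\phi+\tilde\beta\sqrt{1-\beta^2}\,\zeta^{-1}\bar{\tilde\phi}.
\]
One more rank one update gives
\begin{equation}\label{det}
\det(I-\cT_{ab})=\pi_{r-1}\pi_{r'-1}\Big[s_{r'-1}
-c\,\frac{1-\tilde\beta^2+\tilde\beta^2(1-\beta^2)s_{r'-1}/s_{r-1}}{(1-\beta\tilde\beta)^2}\Big].
\end{equation}
If $\tilde\beta=0$, the last function has no negative part and the negative block
does not involve $\beta$. For every $r\ge r'$ the determinant is then independent
of $\beta$. Evaluating it at $\beta=0$ gives $\pi_{r'-1}^2s_{r'}^{r-r'+1}$.

Write $\LR_J/n=J_0-J_1$, where $J_0$ collects the two stacks of differences. The
last formula shows that the asymptotic variance of $J_0$ and its covariance with
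$J_1$ both equal $-2\log(s_k/s_{k-1})$. For two stacks of levels, (\ref{det})
equals
\[
\frac{\pi_{r-1}^2s_rs_{r-2}}{2s_{r-1}}\quad(r=r'),\qquad
\frac{\pi_k^2s_{k-1}^2}{2s_{k-1/2}^2}\quad(r=k+1,\ r'=k).
\]
So $J_1$ has asymptotic variance
$-2\log\{s_{k+1}s_{k-2}s_{k-1/2}^4/(s_k^2s_{k-1}^4)\}$, and the formula for
$\sigma_J^2$ follows. With $x=c^2/(4s_{k-1/2}^2)$, it reads
$2\log\{(1-x)^3/(1-9x)\}$, which is positive.

For the means, $\tr\{\cJ\log(I-\cT_{aa})\}$ is the logarithm of the ratio of the
determinants on even and on odd functions. Each contains one copy of $\cE_{r-1}$,
while $1$ and $|\phi|^2$ are even. The ratio is thus the bracket in (\ref{det}).
This is $s_r$ for differences and $s_rs_{r-2}/(2s_{r-1})$ for levels.

For differences, the Toeplitz ratio in (\ref{mean}) is $w_r^{n-q_0}$. For levels,
put $q=q_1$ and let $\mathcal C$ be the $(n-q)\times n$ matrix of the filter
$(1-B)^{q-1}(1-\beta_rB)$. Its last $n-q$ columns form a unit triangular matrix.
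Hence $\det(\mathcal C\mathcal C')$ is the Gram determinant of any basis of its
kernel, divided by the squared determinant of the first $q$ rows of that basis.
Take the sequences $\binom tj$, $0\le j\le q-2$, and $\beta_r^t$, for $0\le t<n$.
The divisor is $(1-\beta_r)^{2(q-1)}$. The squared distance from $\beta_r^t$ to
the span of the other sequences is $(1-\beta_r^2)^{-1}+O(1/n)$. Up to a factor
free of $r$, the Toeplitz ratio is therefore
\[
w_r^{n-q}(1-\beta_r)^{-2(q-1)}(1-\beta_r^2)^{-1}\{1+o(1)\}.
\]
Omit the terms linear in $r$ that are common to both kinds of stack, and the terms
free of $r$. All of these cancel in (\ref{joh}). Then (\ref{mean}) is
$-ne_r+(q_0+\frac12)\log s_r$ for differences, and
\[
n(e_{r-2}-e_{r-1}-e_r)+(q_1+\tfrac12)\log(s_rs_{r-1}s_{r-2})-2\log s_{r-1}+o(1)
\]
for levels. Their signed sum is $\mu_J+o(1)$. When $k=1$, the empty stack is
consistent with these formulas because $s_0=1$. This proves (a).

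For general $\gamma$, each $F$ is multiplied by $|1-\gamma\zeta|^{-2}$. By
uniqueness and orthogonal invariance, the minimizer is still $g_0\otimes I_p$.
Thus $\min\Phi$ is the value of a problem of fixed dimension depending smoothly on
$(c,\gamma)$. Its minimizer is unique and stays locally in a compact set. The
value is continuous, so Theorem \ref{main} gives the limit $L(\gamma)$. By the
envelope theorem, its derivative in $\gamma$ at zero is
\[
\int2\cos\lambda\,\Big(1-\frac\omega w\Big)=c\int2\cos\lambda\,(r-1+|\phi|^2)=2c\beta_r .
\]
Hence $L'(0)=2c(\beta_k-\beta_{k+1})=4c^3/(s_{k-1}s_{k-2})$ at $c=c_*$. \qed

\medskip
It remains to bound the prewhitening error. The next lemma plays the role of the
bounds on the remainders of the Fourier transforms in Shao (2009). Let $\Pi=P'P$.
Call a family of functions $\phi$ \emph{regular} if
$\|\phi\|_\infty+\|\Pi_0[\phi]-[\phi]\Pi_0\|_2$ is bounded uniformly in $n$.

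\begin{lemma}\label{remainder}
We have $\|\Pi-\Pi_0\|_2^2\le C\log n$. For regular $\phi,\psi$,
\[
\|\T(\phi)\T(\psi)-\T(\phi\psi)\|_1\le C\log n,\qquad
\Big|\tr\T(\phi)-n\int\phi\Big|\le C\log n .
\]
The functions $\omega$ and $x'Fx$, $|x|=1$, are regular. Regularity is preserved
by sums, averages and products, and by reciprocals of functions bounded away from
zero.
\end{lemma}

\noindent{\bf Proof.}
By Widom (1973), for each $\nu>-1/2$ there is $C_\nu>0$ such that
\begin{equation}\label{widom}
D_k(|1-\zeta|^{2\nu})\sim C_\nu k^{\nu^2},\qquad k\to\infty .
\end{equation}
Let $\Pi_1$ project on the coordinates $q+1,\dots,n$. These columns of $\Theta$
form a unit triangular matrix, so
$\det(P\Pi_1P')=1/D_{n-q}(|1-\zeta|^{2(q-\delta)})$. Using $1-x\le-\log x$,
\[
\|\Pi-\Pi_1\|_2^2=2\tr(I-P\Pi_1P')\le-2\log\det(P\Pi_1P')\le C\log n .
\]
Since $\Pi_0-\Pi_1$ has rank $q$, the first bound follows.

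For regular $\phi$, the commutator of $[\phi]$ with $\Pi$ therefore has
Hilbert--Schmidt norm $O(\sqrt{\log n})$. The product bound follows from
$\T(\phi\psi)-\T(\phi)\T(\psi)=P[\phi](I-\Pi)[\psi]P'$. Next, let $U=\Pi-\Pi_0$,
so that $\tr\T(\phi)-n\int\phi=\tr(U[\phi])$. Split into blocks according to
$\Pi_0$. The diagonal blocks of $U$ agree up to sign with those of $U^2$, and have
trace norm $O(\log n)$. The off-diagonal blocks of $U$ are paired with those of
$[\phi]$, and contribute $O(\sqrt{\log n})$.

If $\phi$ has Fourier coefficients $\phi_h$, scalar or vector valued, its
commutator with $\Pi_0$ has squared Hilbert--Schmidt norm at most
$2\sum|h||\phi_h|^2$. This sum is bounded for $\Psi^*x$ by Assumption
\ref{a3}(i). It is finite for $\omega$, which is constant if $\delta=0$ and has
coefficients $O(|h|^{-1-2\delta})$ otherwise. The product rule for commutators
handles $x'Fx=|\Psi^*x|^2$ and gives the remaining assertions. \qed

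\end{document}
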